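\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumitem,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ran}{ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
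\renewcommand{\epsilon}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1:}}

\begin{document}

\title{Spectra of random matrices, Loewner chains and SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper constructs random matrices whose eigenvalues converge to the Schramm-Loewner evolution. The matrix is the sum of a diagonal matrix, which samples a driving function on a logarithmic scale, and an anti-Hermitian Wigner matrix with variance profile $2/(\max\{j,k\}\log N)$. For a Brownian driving function with $\kappa\in(0,4]\cup[8,\infty)$, the spectrum converges in the Hausdorff metric to the $\mathrm{SLE}_\kappa$ curve together with its mirror image, and the local numbers of eigenvalues recover the time parametrization. With Gaussian entries the same holds for every slit with a H\"older continuous driving function. For an arbitrary continuous driving function, real or complex, the pseudospectra converge to the Loewner hull. Finally, the Hermitian version of the model yields the conformal welding and monotone convolution hemigroups.
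\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and overview of the main results}
A chordal Loewner chain describes a growing family of compact sets, called hulls, through the differential equation
\begin{equation}\label{eq:LDE}
\partial_t g_t(z)=\frac{2}{g_t(z)-W_t},\qquad g_0(z)=z.
\end{equation}
When the driving function is $W=\sqrt\kappa B$ for a Brownian motion $B$, the hulls are traced by the Schramm-Loewner evolution $\mathrm{SLE}_\kappa$ \cite{Sch00,RS05,LSW04}.

Loewner chains also belong to non-commutative probability. After the work of Bauer \cite{Bau03,Bau04} and Schlei{\ss}inger \cite{Sch17}, they were identified in \cite{FHS20} with processes of monotonically independent increments. Hasebe and Hotta \cite{HH22} then put them in bijection with classical additive processes on the unit circle by matching generators, and the real line was treated in \cite{HHM}. These correspondences turn the conformal maps into transforms of spectral measures. The hull, which is the main object in SLE, appears only indirectly, as a set of omitted values.

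The goal of this paper is to show that the hull is itself a spectrum. Let $(\xi_{jk})$ be an $N\times N$ Hermitian Wigner matrix, and put
\begin{equation}\label{eq:model}
\begin{gathered}
X_{jk}=\sqrt{\frac{2}{\max\{j,k\}\log N}}\;\xi_{jk},\qquad t_j=1-\frac{\log j}{\log N},\\
A_N=\diag(W_{t_1},\dots,W_{t_N})+iX.
\end{gathered}
\end{equation}
The upper left corners of $X$ form a matrix-valued process with independent increments, and time is the logarithm of the dimension. We prove the following.
\begin{enumerate}[label=\rm(\Roman*)]
\item\label{I} If $W=\sqrt\kappa B$ with $\kappa\in(0,4]\cup[8,\infty)$, then the spectrum of $A_N$ converges in the Hausdorff metric, in probability, to the union of the $\mathrm{SLE}_\kappa$ curve $\gamma[0,1]$ and its mirror image. A region first entered by the curve at time $t$ contains $N^{1-t+o(1)}$ eigenvalues. For Gaussian entries, the same holds for every slit with a H\"older continuous driving function (Theorem \ref{thm:main} and Remark \ref{rem:exp}).
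\item For every continuous $W\colon[0,1]\to\C$, the pseudospectra of $A_N$ converge to the hull at time $1$, and one entry of the resolvent converges to $1/(g_1-W_1)$ (Theorem \ref{thm:pseudo}).
\item If $iX$ is replaced with $X$, then pairing the $k$-th smallest with the $k$-th largest eigenvalue gives in the limit the conformal welding (Theorem \ref{thm:weld}). General diagonal entries give the monotone convolution hemigroups of finite variance (Theorem \ref{thm:CH}).
\end{enumerate}
Figure \ref{fig} summarizes the correspondence.

\begin{figure}[h]
\begin{tabular}{rcl}
Schur complements of $z-A_N$ & $\longleftrightarrow$ & Loewner maps\\
pseudospectrum & $\longleftrightarrow$ & hull\\
spectrum & $\longleftrightarrow$ & curve\\
logarithm of the number of eigenvalues & $\longleftrightarrow$ & time\\
ordered Hermitian eigenvalues & $\longleftrightarrow$ & conformal welding
\end{tabular}
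\caption{Matrices and Loewner chains}\label{fig}
\end{figure}

There are two difficulties in \ref{I}. First, the empirical eigenvalue distribution converges to the point mass at $W_0$, so the curve is drawn entirely by a vanishing fraction of the eigenvalues. Second, $A_N$ is not normal, so a large resolvent does not by itself produce eigenvalues. We handle the first by an approximate triangular factorization of $z-A_N$, valid in operator norm. We handle the second by applying the Poisson-Jensen formula to a Schur complement near the tip of the curve.

For $4<\kappa<8$ we prove that the eigenvalues approach every point of the curve and stay near the hull. We do not decide whether they also enter the regions that the curve swallows.

\subsection{Further backgrounds: matrix models in non-commutative probability}
The Bercovici-Pata correspondence between classical and free probability has matrix models due to Benaych-Georges \cite{BG05}, Cabanal-Duvillard \cite{CD05} and, on the unit circle, C\'ebron \cite{Ceb16}. Lenczewski \cite{Len14} obtained asymptotic monotone independence from blocks of very different sizes; see also \cite{CLS,CDG}. The variance profile in \eqref{eq:model} is a continuous version of his idea, and this is the closest earlier work known to us. Those results concern moments, which do not detect the eigenvalues studied here. Loewner chains have also been realized on the monotone Fock space \cite{Jek20} and approximated by comb products of graphs \cite{Sch18}.

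Random matrices have entered SLE through multiple SLE, where Dyson's Brownian motion supplies the driving functions \cite{Car03,CLM}. In the present paper the driving function is an input, and the eigenvalues form the curve. We know of no earlier random matrix whose spectrum converges to an SLE curve. The agreement of spectrum and pseudospectrum has been proved for diagonally deformed matrices with independent entries and a variance profile of order $1/N$ \cite{AK}; our matrices are outside that class.

\subsection{Organization of the paper}
Section \ref{sec:model} fixes the notation and proves a quadratic relation for the triangular part of $X$. Section \ref{sec:pseudo} derives the factorization and the convergence of pseudospectra. Section \ref{sec:eig} contains the main result on eigenvalues. Section \ref{sec:herm} treats the Hermitian models. Two standard concentration inequalities are collected in Appendix \ref{app}.

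\section{The matrix model and a quadratic relation}\label{sec:model}

\subsection{Preliminaries on Loewner chains}
Let $W\colon[0,1]\to\C$ be continuous. We solve \eqref{eq:LDE} for all $z\in\C$ and write $Z_t(z)=g_t(z)-W_t$. Let $\tau(z)$ be the first time at which $Z_t(z)$ tends to $0$. Here $\tau(W_0)=0$, and $\tau(z)=\infty$ if the solution exists on $[0,1]$. The \emph{hull} $K_t=\{z:\tau(z)\le t\}$ is compact, and $K_t=\bigcap_{t'>t}K_{t'}$ for $t<1$. For complex $W$ it is the left hull of \cite{GP}.

Suppose that $W$ is real; see \cite[Chapters 4 and 6]{Law05} for this case. Then $K_t$ is the usual hull in the upper half-plane $\C^+$, closed and joined with its mirror image. The set $\C\setminus K_t$ is connected, and $g_t$ maps $\C^+\setminus K_t$ conformally onto $\C^+$. We say that $W$ \emph{generates a curve} if
\[
\gamma(t)=\lim_{y\downarrow0}g_t^{-1}(W_t+iy)
\]
exists and is continuous in $t$. In that case $\C^+\setminus K_t$ is the unbounded component of $\C^+\setminus\gamma[0,t]$, and we put
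\[
\Gamma_t=\gamma[0,t]\cup\{\bar z:z\in\gamma[0,t]\}\subset K_t.
\]
The curve is a \emph{slit} if it is injective and $\gamma(0,1]\subset\C^+$; then $K_t=\Gamma_t$.

We use the following theorem of \cite{RS05,LSW04}. Almost surely $\sqrt\kappa B$ generates a curve. It is a slit for $\kappa\le4$, and it is space-filling, with $K_t=\Gamma_t$ for all $t$, for $\kappa\ge8$.

\subsection{The matrix model}
Throughout the paper, the Hermitian matrix $(\xi_{jk})$ in \eqref{eq:model} satisfies the following conditions:
\begin{enumerate}[label=\rm(X\arabic*)]
\item\label{X1} the entries with $j\ge k$ are independent and centered, and $\E|\xi_{jk}|^2=1$ for $j>k$;
\item\label{X2} $\E\exp(|\xi_{jk}|^2/b_0^2)\le2$, where $b_0$ does not depend on $j,k,N$.
\end{enumerate}

\begin{example}
In the GUE, the entries are standard complex Gaussians below the diagonal and standard real Gaussians on it. One may also take $\xi_{jj}=0$ and $\xi_{jk}=\pm i$ with independent fair signs for $j>k$. For real $W$ the matrix $A_N$ is then real, and is antisymmetric off the diagonal.
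\end{example}

\begin{notation}
We write $L=\log N$ and $A=A_N$, and $N$ is always assumed large. ``With high probability'' means with probability tending to $1$. The positive constants $C,c$ do not depend on $N$. We decompose $X=T+T^*+X_{\rm d}$ with $T$ strictly lower triangular and $X_{\rm d}$ diagonal. For a function $\varphi$ on $[0,1]$ we put
\[
[\varphi]=\diag(\varphi(t_1),\dots,\varphi(t_N)),\qquad (\cI\varphi)(t)=2\int_0^t\varphi(s)\,ds.
\]
Thus $A=[W]+iX$. Note that $t_1=1$ and $t_N=0$.
\end{notation}

\subsection{The quadratic relation}
For a diagonal matrix $\Phi=\diag(\Phi_j)$, let $\cI_N(\Phi)$ be the diagonal matrix with $k$-th entry $\sum_{j>k}2\Phi_j/(jL)$. This is the expectation of $T^*\Phi T$.

\begin{proposition}\label{prop:quad}
Let $\Phi$ be deterministic and diagonal with $\|\Phi\|\le1$. With probability at least $1-1/L$,
\[
\|T^*\Phi T-\cI_N(\Phi)\|\le L^{-1/4},\qquad\|T\|\le2,\qquad\|X_{\rm d}\|\le L^{-3/8},
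\]
and every row of $T$ has Euclidean norm at most $L^{-3/8}$.
\end{proposition}

\begin{proof}
Let $T_l$ be the part of $T$ in the rows $2^{l-1}<j\le2^l$. At most $2L$ values of $l$ occur. Put $p=\lceil L^{1/8}\rceil$ and write $T_l=T_l'+T_l''$, where $T_l'$ consists of the columns $k\le2^{l-p}$. Let $T'=\sum_lT_l'$ and $T''=\sum_lT_l''$.

\step{1} the part near the diagonal.
The matrix $T_l$ has at most $2^l$ non-zero rows and columns, and $2/(jL)\le4/(2^lL)$ in its rows. Apply Lemma \ref{lem:conc} \ref{c1} with $s=cL^{1/8}$. Outside an event of probability $CL\exp(-cL^{1/4})$ we have $\|T_l\|\le L^{-3/8}$ for all $l$, which also bounds the rows. Moreover,
\[
\PP(\|X_{\rm d}\|>L^{-3/8})\le\sum_{j\ge1}2\exp(-cjL^{1/4}).
\]
We have $T''^*T''=\sum_lT_l''^*T_l''$, and the $l$-th term is supported on the indices in $(2^{l-p},2^l]$. These intervals are disjoint when $l$ runs through a residue class modulo $p$. Hence
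\[
\|T''\|^2\le pL^{-3/4}\le2L^{-5/8}.
\]

\step{2} the part far from the diagonal.
For $l\ge p$,
\[
T_l'^*\Phi T_l'=\sum_{2^{l-1}<j\le2^l,\ j\le N}\frac{2\Phi_j}{jL}\,y_j^*y_j,\qquad y_j=(\xi_{jk})_{k\le2^{l-p}}.
\]
Apply Lemma \ref{lem:conc} \ref{c2} with $a=2^l$, $b=2^{l-p}$ and $\epsilon=2^{-p/4}$, so that $a\epsilon^2=2^{p/2}b$. The sum is within $4\epsilon/L$ of its expectation, outside an event of probability $C\exp(-c2^{p/2})$. Summing over $l$ shows that $T'^*\Phi T'$ is within $8\epsilon$ of its expectation.

This expectation is diagonal. Its $k$-th entry differs from that of $\cI_N(\Phi)$ only by terms with $k<j<2^pk$, whose total is at most $2p/L$. Thus
\[
\|T'^*\Phi T'-\cI_N(\Phi)\|\le8\cdot2^{-p/4}+2p/L.
\]
The same estimate for $\Phi=I$ gives $\|T'\|^2\le2+o(1)$. By Step 1, $\|T\|\le2$ and $\|T^*\Phi T-T'^*\Phi T'\|\le CL^{-5/16}$. The exceptional probabilities add up to less than $1/L$.
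\end{proof}

Put $\delta=1/\lceil L^{1/8}\rceil$ and partition $[0,1]$ into $1/\delta$ intervals $J$ of length $\delta$. Let $\Omega_N$ be the event that the conclusions of Proposition \ref{prop:quad} hold for all the matrices $\Phi=[1_J]$. This event depends only on $X$, and $\PP(\Omega_N)\to1$. We write $\osc_\delta$ for the modulus of continuity at scale $\delta$.

\begin{corollary}\label{cor:quad}
On $\Omega_N$, for every $t\in[0,1]$ and every $\varphi$ that is continuous on $[0,t]$ and zero on $(t,1]$,
\[
\|T^*[\varphi]T-[\cI\varphi]\|\le C\big(\osc_\delta(\varphi|_{[0,t]})+\delta\|\varphi\|_\infty\big),
\]
where $C$ is an absolute constant.
\end{corollary}

\begin{proof}
Comparing sums with integrals gives $\|\cI_N([1_J])-[\cI1_J]\|\le C/L$. Hence
\[
\|T^*[1_J]T-[\cI1_J]\|\le C\delta^2,\qquad\|[1_J]T\|^2\le C\delta.
\]
Write $\varphi=\varphi_0+\varphi_1+\varphi_2$ as follows. The function $\varphi_0$ is constant on each $J$ and bounded by $\|\varphi\|_\infty$. The function $\varphi_1$ is bounded by $\osc_\delta(\varphi|_{[0,t]})$. The function $\varphi_2$ is supported on the interval $J$ containing $t$ and bounded by $\|\varphi\|_\infty$. The first displayed estimate handles $\varphi_0$, the bound $\|T\|\le2$ handles $\varphi_1$, and the second displayed estimate handles $\varphi_2$.
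\end{proof}

\begin{remark}
The relation $T^*[\varphi]T=[\cI\varphi]$ is, up to normalization, the one satisfied by Muraki's creation operator on the monotone Fock space \cite{Mur97}. What we need is that it holds in operator norm.
\end{remark}

\section{Loewner hulls as pseudospectra}\label{sec:pseudo}
In this section $W\colon[0,1]\to\C$ is any continuous function. We show that the Schur complements of $z-A$ follow the Loewner equation.

\subsection{Ideas from Schur complements}
Let us eliminate the coordinates of $z-A$ in the order $N,N-1,\dots$. If fluctuations are ignored, the pivots $d_k$ satisfy
\[
d_k\approx z-W_{t_k}+\sum_{j>k}\frac{2}{jL}\,\frac1{d_j}.
\]
This is a Riemann sum for the integral form of \eqref{eq:LDE}, so $d_k\approx Z_{t_k}(z)$. The elimination should therefore break down exactly when $z$ enters the hull.

For $t\in[0,1]$ let
\[
n=n(t)=\#\{j:t_j>t\}=\lceil N^{1-t}\rceil-1.
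\]
Let $P$ be the projection onto the first $n$ coordinates and $Q=Q_t=I-P$. Subscripts $P,Q$ denote compressions. When $z-A_Q$ is invertible, put
\[
S_t(z)=z-A_P-PAQ(z-A_Q)^{-1}QAP.
\]
This $n\times n$ matrix satisfies
\begin{equation}\label{eq:schur}
\det(z-A)=\det(z-A_Q)\det S_t(z),\qquad S_t(z)^{-1}=\big((z-A)^{-1}\big)_P,
\end{equation}
the second identity holding when $z-A$ is invertible.

\subsection{The factorization}
For $t<\tau(z)$ define
\[
\Lambda=\Lambda(z,t)=\max\Big\{2,\ \max_{s\le t}\frac1{|Z_s(z)|},\ \exp\int_0^t\frac{2\,ds}{|Z_s(z)|^2}\Big\},\qquad\omega=\delta+\osc_\delta W.
\]
Then $\omega\to0$ as $N\to\infty$, and $\Lambda(\cdot,t)$ is bounded on compact subsets of $\C\setminus K_t$.

\begin{proposition}\label{prop:fact}
There are absolute constants $c_0,C$ such that the following hold on $\Omega_N$ whenever $t<\tau(z)$ and $\Lambda^{12}\omega\le c_0$.
\begin{enumerate}[label=\rm(\arabic*)]
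\item\label{f1} The matrix $z-A_Q$ is invertible and $\|(z-A_Q)^{-1}\|\le8\Lambda^9$.
\item\label{f2} If $t<1$, then $\|S_t(z)-(g_t(z)-A_P)\|\le C\Lambda^{11}\omega$.
\item\label{f3} If $t=1$, then $|(z-A)^{-1}_{11}-1/Z_1(z)|\le C\Lambda^{13}\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $m(s)=1/Z_s(z)$ for $s\le t$ and $m(s)=0$ for $s>t$. On $[0,t]$ we have $\osc_\delta Z\le2\Lambda\omega$, and so $\osc_\delta m\le2\Lambda^3\omega$. Define
\[
M=[m],\qquad R=I-iMT,\qquad R'=I-iT^*M,\qquad\Delta=(g_t(z)-A_P)\oplus[Z]_Q.
\]

\step{1} the algebraic identity.
Since $\Delta M=M\Delta=Q$,
\[
R'\Delta R=\Delta-iQT-iT^*Q-T^*MT.
\]
Triangularity gives $X=PXP+QT+T^*Q+QX_{\rm d}$. The Loewner equation gives $g_{\min\{s,t\}}(z)=z+(\cI m)(s)$. Therefore
\[
z-A=R'\Delta R+E,\qquad E=T^*MT-[\cI m]-iQX_{\rm d}.
\]
By Corollary \ref{cor:quad}, $\|E\|\le C\Lambda^3\omega$.

\step{2} bounds for the triangular factors.
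Let $d=\exp(8\,\cI(|m|^2))$ and $D=[d]$. Then $1\le d\le\Lambda^8$ and $\cI(|m|^2d)=(d-1)/8$. On $[0,t]$ the function $|m|^2d$ is bounded by $\Lambda^{10}$, and $\osc_\delta(|m|^2d)\le20\Lambda^{12}\omega$. If $c_0$ is small, Corollary \ref{cor:quad} yields
\[
T^*M^*DMT\le\tfrac18(D-I)+C\Lambda^{12}\omega I\le\tfrac14D.
\]
This says that $\|D^{1/2}MTD^{-1/2}\|\le1/2$. The same holds with $M^*$ in place of $M$. The Neumann series now gives $\|R^{-1}\|,\|R'^{-1}\|\le2\Lambda^4$.

\step{3} conclusion.
We have $z-A=R'(\Delta+E')R$, where $\|E'\|\le C\Lambda^{11}\omega\le1/(2\Lambda)$ if $c_0$ is small. Since $\|\Delta_Q^{-1}\|\le\Lambda$, we get $\|(\Delta+E')_Q^{-1}\|\le2\Lambda$. With respect to $\ran P\oplus\ran Q$,
\[
R=\begin{pmatrix}I&0\\ *&R_Q\end{pmatrix},\qquad R'=\begin{pmatrix}I&*\\0&R'_Q\end{pmatrix}.
\]
Hence $z-A_Q=R'_Q(\Delta+E')_QR_Q$, which proves \ref{f1}.

Multiplication by such factors does not change the Schur complement. So $S_t(z)$ is the Schur complement of $\Delta+E'$, and it differs from $\Delta_P$ by at most $\|E'\|+2\Lambda\|E'\|^2\le2\|E'\|$. This proves \ref{f2}.

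If $t=1$, then $Q=I$ and $\Delta^{-1}=M$. The first row of $T$ vanishes, so $e_1^*R=e_1^*$ and $R'e_1=e_1$. Hence $(z-A)^{-1}_{11}=(\Delta+E')^{-1}_{11}$, which is within $2\Lambda^2\|E'\|$ of $M_{11}=1/Z_1(z)$.
\end{proof}

\begin{remark}
Exact factorizations of this type on the full Fock space were used by Haagerup \cite{Haa97} and Lehner \cite{Leh99}.
\end{remark}

The block $A_P$ is close to a scalar in the Hilbert-Schmidt norm.

\begin{lemma}\label{lem:HS}
On $\Omega_N$, for $t<1$, we have $\|A_P-W_t\|_{\HS}\le C(1+\|W\|_\infty)\,\omega\sqrt n$. In particular $\|A-W_0\|_{\HS}=o(\sqrt N)$.
\end{lemma}

\begin{proof}
The bounds on $X_{\rm d}$ and on the rows of $T$ give $\|X_P\|_{\HS}\le3L^{-3/8}\sqrt n$. Among the indices $j\le n$, at most $N^{1-t-\delta}\le(n+1)e^{-\delta L}\le2n\delta^2$ satisfy $t_j>t+\delta$. For the others $|W_{t_j}-W_t|\le\omega$. This proves the first claim. For the second take $t=0$, and note that $A-PAP$ is then bounded and has rank at most $2$.
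\end{proof}

Together with Proposition \ref{prop:fact} \ref{f2}, and under its assumptions, this gives
\begin{equation}\label{eq:HS}
\|S_t(z)\|_{\HS}\le\big(|Z_t(z)|+C(1+\|W\|_\infty)\Lambda^{11}\omega\big)\sqrt n.
\end{equation}

\subsection{Convergence of pseudospectra}
Let $\nu_N(z,\epsilon)$ be the number of singular values of $z-A_N$ that are at most $\epsilon$. The \emph{$\epsilon$-pseudospectrum} is $\sigma_\epsilon(A_N)=\{z:\nu_N(z,\epsilon)\ge1\}$.

\begin{theorem}\label{thm:pseudo}
Let $W\colon[0,1]\to\C$ be continuous and $t\in[0,1]$.
\begin{enumerate}[label=\rm(P\arabic*)]
\item\label{P1} $(z-A_N)^{-1}_{11}\to1/(g_1(z)-W_1)$ locally uniformly on $\C\setminus K_1$, in probability.
\item\label{P2} If $F$ is compact and disjoint from $K_t$, then there is $\epsilon>0$ such that, with high probability, $\nu_N(z,\epsilon)<N^{1-t}$ for all $z\in F$.
\item\label{P3} If $z\in K_t$ and $\epsilon>0$, then $\nu_N(z,\epsilon)\ge\frac12N^{1-t}$ with high probability.
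\end{enumerate}
Consequently, for every neighborhood $V$ of $K_1$ and every sufficiently small $\epsilon>0$, we have $K_1\subset\sigma_\epsilon(A_N)\subset V$ with high probability.
\end{theorem}

\begin{proof}
We work on $\Omega_N$. Statement \ref{P1} is Proposition \ref{prop:fact} \ref{f3}. For $v\in\ran Q$ we have $\|(z-A)v\|\ge\|v\|/(8\Lambda^9)$. Since $\ran Q$ has codimension $n(t)<N^{1-t}$, the min-max principle gives \ref{P2}.

If $\tau(z)=0$, then \ref{P3} follows from the second claim of Lemma \ref{lem:HS}. Otherwise choose $s<\tau(z)$ with $|Z_s(z)|<\epsilon/3$, and use the decomposition $P,Q$ at time $s$. By \eqref{eq:HS}, $\|S_s(z)\|_{\HS}\le\frac\epsilon2\sqrt{n(s)}$. So $\|S_s(z)v\|\le\epsilon\|v\|$ on a subspace of $\ran P$ of dimension at least $\frac34n(s)\ge N^{1-t}$. The vector $\tilde v=v+(z-A_Q)^{-1}QAv$ satisfies
\[
(z-A)\tilde v=S_s(z)v,\qquad\|\tilde v\|\ge\|v\|.
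\]
The min-max principle gives \ref{P3}.

For the last claim take $t=1$, and use that $\|A\|\le\|W\|_\infty+5$ and that the least singular value of $z-A$ is $1$-Lipschitz in $z$.
\end{proof}

\section{Convergence of eigenvalues to Loewner curves}\label{sec:eig}
From now on $W$ is real. We consider two cases:
\begin{enumerate}
\item[(B)] $W=\sqrt\kappa B$, where $\kappa>0$ and $B$ is a standard Brownian motion independent of $(\xi_{jk})$;
\item[(G)] $W$ is deterministic, H\"older continuous and generates a slit, and $(\xi_{jk})$ is a GUE matrix.
\end{enumerate}
Let $\cN_N(V)$ be the number of eigenvalues of $A_N$ in $V$, counted with algebraic multiplicity. The following is the main result of this paper.

\begin{theorem}\label{thm:main}
Assume {\rm(B)} or {\rm(G)}. For every $t\in(0,1]$, compact $F\subset\C$ and open $U\subset\C$,
\begin{align}
\PP\big(F\cap K_t=\emptyset\text{ and }\cN_N(F)\ge N^{1-t}\big)&\to0,\label{eq:up}\\
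\PP\big(U\cap\Gamma_t\ne\emptyset\text{ and }\cN_N(U)<N^{1-t}\big)&\to0.\label{eq:low}
\end{align}
In case {\rm(G)}, and in case {\rm(B)} with $\kappa\in(0,4]\cup[8,\infty)$, the Hausdorff distance between the spectrum of $A_N$ and $\Gamma_1$ tends to $0$ in probability.
\end{theorem}

\begin{remark}\label{rem:exp}
Suppose that $K_t=\Gamma_t$ for all $t$. Let $U$ be a bounded open set that meets $\Gamma_1$, and suppose that $U$ and its closure have the same entrance time $t_U=\inf\{t:\Gamma_t\cap U\neq\emptyset\}$. Then \eqref{eq:up} and \eqref{eq:low} give $\log\cN_N(U)/\log N\to1-t_U$. Thus the eigenvalues recover the parametrization even when the curve is space-filling.
\end{remark}

For the proof we prepare three lemmas.

\subsection{The upper bound}

\begin{lemma}\label{lem:up}
Let $t<1$, and let $F$ be compact and disjoint from $K_t$. There is $C=C(W,F,t)$ such that $\cN_N(F)\le Cn(t)$ on $\Omega_N$ for large $N$.
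\end{lemma}

\begin{proof}
Fix $z_1\notin K_t$ with $|z_1|>\|W\|_\infty+6$. Since $\C\setminus K_t$ is connected, there is a domain $V\supset F\cup\{z_1\}$ that is relatively compact in $\C\setminus K_t$. By Proposition \ref{prop:fact}, $S_t$ is holomorphic on $V$ and $|\det S_t|\le C^n$ there. By \eqref{eq:schur}, the zeros of $\det S_t$ in $V$ are the eigenvalues of $A$ in $V$. Also $|\det S_t(z_1)|\ge1$, because $\|(z_1-A)^{-1}\|\le1$. The Poisson-Jensen inequality gives $\sum_\lambda\mathcal G_V(z_1,\lambda)\le n\log C$, where $\lambda$ runs over these zeros and $\mathcal G_V$ is the Green function. Since $\mathcal G_V(z_1,\cdot)$ has a positive lower bound on $F$, the claim follows.
\end{proof}

\subsection{A lower bound for determinants}
For $t\in(0,1)$ put
\[
u_t(z)=\frac1{n(t)}\log|\det S_t(z)|,\qquad\Xi_t(z)=\big(u_t(z)+\tfrac12\log L\big)^-,
\]
where $x^-=\max\{-x,0\}$. The next estimate holds on the hull as well, where Proposition \ref{prop:fact} gives no information. The idea that Gaussian noise controls determinants of non-normal matrices goes back to \'Sniady \cite{Sni02}. Here we use only the randomness already present in $A$.

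\begin{lemma}\label{lem:det}
Assume {\rm(B)} or {\rm(G)}, and let $t\in(0,1)$. For large $N$ and all $\rho>0$,
\[
\E\iint_{|x+iy|<\rho}\Xi_t(x+iy)\,dx\,dy\le C\rho^2.
\]
\end{lemma}

\begin{proof}
Note that $n\,\Xi_t=\log^-|\det(\sqrt L\,S_t)|$. Below we condition on variables that determine $A_Q$. By Fubini's theorem it suffices to bound the conditional expectation of $\Xi_t(z)$ by a constant for each $z$ outside the spectrum of $A_Q$.

Let $f$ be a polynomial of degree $k$ with leading coefficient $a$. Let $w$ be a standard real Gaussian or uniformly distributed on the unit circle $\T$. Since $\sup_{w_0\in\C}\E\log^-|w-w_0|<\infty$, factoring $f$ gives
\begin{equation}\label{eq:poly}
\E\log^-|f(w)|\le\log^-|a|+Ck.
\end{equation}

\medskip\noindent\underline{Case (B).}
Put
\[
\chi(s)=\min\{1,L(s-t_{n+1})^+\},\qquad w=\sqrt L\,(B_{t_{n+1}+1/L}-B_{t_{n+1}}).
\]
Then $w$ is a standard Gaussian independent of $B-w\chi/\sqrt L$. Condition on the latter process and on $X$. Since $\chi(t_j)=0$ for $j>n$, only the diagonal of $A_P$ depends on $w$, and
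\[
\sqrt L\,S_t(z)=S'-\sqrt\kappa\,w\,[\chi]_P
\]
with $S'$ fixed. For $j\le n$ we have $\chi(t_j)=\min\{1,\log\frac{n+1}j\}\ge1-\frac j{n+1}$. So the determinant is a polynomial of degree $n$ in $w$ whose leading coefficient has modulus at least
\[
\kappa^{n/2}\,\frac{n!}{(n+1)^n}\ge\kappa^{n/2}e^{-n}.
\]
Now apply \eqref{eq:poly}.

\medskip\noindent\underline{Case (G).}
Every entry of $X_P$ has variance at least $2/(nL)$. So we may realize $X_P$ as $\sqrt{2/(nL)}\,G$ plus an independent matrix, where $G$ is an $n\times n$ GUE matrix. After conditioning on everything except $G$,
\[
\sqrt L\,S_t(z)=S'-i\sqrt{2/n}\,G
\]
with $S'$ fixed. Let $G'$ be an independent copy of $G$, and let $w=e^{i\theta}$ be independent and uniform on $\T$. The matrix
\[
G_\theta=G\cos\theta+G'\sin\theta=\frac w2(G-iG')+\frac1{2w}(G+iG')
\]
has the same law as $G$. Given $G$ and $G'$, the function $w^n\det(S'-i\sqrt{2/n}\,G_\theta)$ is a polynomial of degree $2n$ in $w$. Its leading coefficient is $\det(-iY/\sqrt n)$, where $Y=(G-iG')/\sqrt2$.

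The entries of $Y$ are independent standard complex Gaussians. By Gram-Schmidt orthogonalization, $|\det Y|^2$ is a product of Gamma variables $\mathsf g_k$ of shapes $k=1,\dots,n$. Hence
\[
\E\log^-|\det(Y/\sqrt n)|\le\frac12\sum_{k=1}^n\Big(\log\frac nk+\E\log^-\frac{\mathsf g_k}k\Big)\le Cn,
\]
and \eqref{eq:poly} completes the proof.
\end{proof}

\subsection{Exposed curves}
We need many times at which the tip of the curve can be surrounded by a loop that lies mostly outside the hull. We denote by $|\cdot|$ the normalized length on $\T$, and by $\D$ the unit disk.

\begin{definition}
A Loewner curve $\gamma$ is \emph{exposed} if the following holds. For every open interval $J\subset(0,1)$ and every $\epsilon>0$, there are a rational $t\in J$ and a univalent function $\psi$ on a neighborhood of $\overline\D$ such that
\begin{enumerate}[label=\rm(EX\arabic*)]
\item\label{EX1} $\psi(0)=\gamma(t)$ and $\diam\psi(\overline\D)<\epsilon$;
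\item\label{EX2} $|\{\zeta\in\T:\psi(\zeta)\in K_t\}|<\epsilon$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:exposed}
Every slit is exposed. For every $\kappa>0$, the $\mathrm{SLE}_\kappa$ curve is almost surely exposed.
\end{lemma}

\begin{proof}
Let $\gamma$ be a slit and $t\in J$ be rational. By the Schoenflies theorem, a homeomorphism of the plane maps $\gamma[0,t]$ to a segment. So $\gamma(t)$ lies in a Jordan domain of diameter less than $\epsilon$, with closure in $\C^+$, whose boundary meets $\gamma[0,t]$ in exactly one point. Let $\psi_0$ be a Riemann map onto it with $\psi_0(0)=\gamma(t)$; it extends to a homeomorphism of the closures. For all $\zeta\in\T$ but one, $\psi_0(r\zeta)\notin K_t$ when $r$ is near $1$. By dominated convergence, $\psi(\zeta)=\psi_0(r\zeta)$ works for $r$ near $1$.

Now let $W=\sqrt\kappa B$, and fix a rational $\eta\in(0,1/2)$. Call an interval $[s,s+\ell]$ with rational endpoints \emph{flat} if $|W-W_s|\le\eta\sqrt\ell$ on it. This event has a positive probability that does not depend on the interval, and it is independent for disjoint intervals. So almost surely every $J$ contains arbitrarily short flat intervals.

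Take a flat interval. Let $\tilde\gamma$ be the curve driven by $r\mapsto(W_{s+\ell r}-W_s)/\sqrt\ell$, and let $\tilde K$ be its hull at time $1$. Put $f(w)=g_s^{-1}(W_s+\sqrt\ell\,w)$ for $w\in\C^+$. Then $f(w)\in K_{s+\ell}$ if and only if $w\in\tilde K$, and $f(\tilde\gamma(r))=\gamma(s+\ell r)$ whenever $\tilde\gamma(r)\in\C^+$.

Points with $|\Re w|>\eta$ move away from the driving function, so $\tilde K\subset\{|\Re w|\le\eta\}$. The half-plane capacity of $\tilde K\cap\C^+$ is $2$, and that of a half-disk of radius $\rho$ is $\rho^2$. Hence $\max|\tilde\gamma|\ge\sqrt2$, and there is a rational $r\in(0,1)$ such that $w_0=\tilde\gamma(r)$ satisfies $\Im w_0>1$. Put
\[
t=s+\ell r,\qquad\psi(\zeta)=f(w_0+\zeta/2).
\]
Then $\psi$ is univalent on $2\D$ and $\psi(0)=\gamma(t)$. The set in \ref{EX2} lies in $\{|\Re\zeta|\le4\eta\}$, so its length is at most $C\eta$. Since $\tilde\gamma$ starts at $0$, it meets the circle $|w-w_0|=1/2$. By Koebe's growth theorem,
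\[
\diam\psi(\overline\D)\le C\min_{\T}|\psi-\psi(0)|\le C\diam\gamma[s,s+\ell].
\]
It remains to take $\eta$ and then $\ell$ small.
\end{proof}

\subsection{Proof of the main theorem}

\noindent{\bf\underline{Idea.}} If $A$ had no eigenvalues near the tip $\gamma(t)$, then $u_t$ would be superharmonic there. Close to the tip, $u_t$ is at most $-\beta\log L$ for a fixed $\beta>0$. On a surrounding loop, $u_t$ is essentially bounded below outside the hull and is essentially at least $-\frac12\log L$ on it. This violates the mean value inequality if the hull occupies a small part of the loop.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:det} and a diagonal argument, every subsequence of $N$ has a further subsequence along which, almost surely, $\Omega_N$ occurs eventually and
\begin{equation}\label{eq:Xi}
\frac{\Xi_t}{\log L}\to0\quad\text{in }L^1_{\rm loc}(\C)\text{ for every rational }t\in(0,1).
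\end{equation}
It suffices to prove the assertions almost surely along such a subsequence. We fix an outcome for which these properties hold, $\gamma$ is exposed, and $W$ is H\"older continuous of some order $\alpha\in(0,1]$. Constants may now depend on the outcome.

\step{1} the upper bound.
Let $F\cap K_t=\emptyset$. If $t=1$, then $\cN_N(F)=0$ for large $N$ by Proposition \ref{prop:fact} \ref{f1}. If $t<1$, then $F\cap K_{t'}=\emptyset$ for some $t'\in(t,1)$, and Lemma \ref{lem:up} gives $\cN_N(F)\le CN^{1-t'}<N^{1-t}$. This proves \eqref{eq:up}.

\step{2} choice of a loop.
Suppose that $U$ meets $\Gamma_{t_*}$, where $t_*\in(0,1]$. We show that $\cN_N(U)\ge N^{1-t_*}$ for large $N$. Replacing $X$ with $-X$ replaces $A$ with $A^*$ and conjugates the eigenvalues, so we may assume that $U$ meets $\gamma[0,t_*]$. Put
\[
\beta=\alpha/120,\qquad\epsilon=\beta/2.
\]
Since $\gamma$ is continuous and exposed, there are a rational $t\in(0,t_*)$ and a function $\psi$ satisfying \ref{EX1} and \ref{EX2} with $\psi(\overline\D)\subset U$. Take a compact set $F_0\subset\T$ with $|F_0|>1-\epsilon$ and $\psi(F_0)\cap K_t=\emptyset$. By compactness there are $r\in(1/2,1)$ and a rational $t'\in(t,1)$ such that
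\[
F=\{\psi(\rho\zeta):r\le\rho\le1,\ \zeta\in F_0\}
\]
is disjoint from $K_{t'}$. Write $n=n(t)$ and $n'=n(t')$. Note that $n'/n\to0$.

\step{3} a lower bound on the loop.
By \eqref{eq:schur},
\[
nu_t(z)=n'u_{t'}(z)+\log\left|\frac{\det(z-A_{Q_{t'}})}{\det(z-A_{Q_t})}\right|.
\]
The quotient is the determinant of a Schur complement of size $n-n'$ whose inverse is a compression of $(z-A_{Q_{t'}})^{-1}$. By Proposition \ref{prop:fact} \ref{f1}, its modulus is at least $C^{-n}$ on $F$. Therefore
\[
u_t^-\le C+\frac{n'}n\big(\tfrac12\log L+\Xi_{t'}\big)\ \text{ on }F,\qquad u_t^-\le\tfrac12\log L+\Xi_t\ \text{ almost everywhere}.
\]
The image of $d\rho\,d\theta$ on $[r,1]\times[0,2\pi)$ under $\psi(\rho e^{i\theta})$ has a bounded density with compact support. So \eqref{eq:Xi} yields
\begin{equation}\label{eq:loop}
\frac1{1-r}\int_r^1\!\int_0^{2\pi}u_t^-(\psi(\rho e^{i\theta}))\,\frac{d\theta}{2\pi}\,d\rho\le\Big(\frac\epsilon2+o(1)\Big)\log L.
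\end{equation}

\step{4} an upper bound near the tip.
Put
\[
y=L^{-\beta},\qquad z_N=g_t^{-1}(W_t+iy),\qquad V_N=g_t^{-1}\big(\{w:|w-W_t-iy|<y/2\}\big).
\]
For $z\in V_N$, the function $Y_s=\Im g_s(z)$ satisfies $Y_s'=-2Y_s/|Z_s|^2$. Hence $Y$ is decreasing, $Y_0^2\le Y_t^2+4\le9$, and
\[
\exp\int_0^t\frac{2\,ds}{|Z_s|^2}=\frac{Y_0}{Y_t}.
\]
Since $Y_t\ge y/2$, we get $\Lambda(z,t)\le6/y$. On the other hand, $\omega\le CL^{-\alpha/8}=Cy^{15}$. So Proposition \ref{prop:fact} applies, and \eqref{eq:HS} gives
\[
\|S_t(z)\|_{\HS}\le\big(\tfrac32y+Cy^4\big)\sqrt n\le2y\sqrt n.
\]
The inequality of arithmetic and geometric means, applied to the squared singular values, shows that
\begin{equation}\label{eq:tip}
u_t\le\log2-\beta\log L\qquad\text{on }V_N.
\end{equation}
Differentiating \eqref{eq:LDE} in $z$ gives $|g_t'(z_N)|\le\Lambda(z_N,t)\le6/y$. By Koebe's one-quarter theorem, $V_N$ contains the disk with center $z_N$ and radius $y^2/48$. Since $z_N\to\gamma(t)=\psi(0)$, the points $\zeta_N=\psi^{-1}(z_N)$ are defined for large $N$ and tend to $0$. Moreover, $\psi$ maps the circle $|\zeta-\zeta_N|=y^3$ into $V_N$.

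\step{5} counting the eigenvalues.
Fix $\rho\in[r,1]$. We apply the Poisson-Jensen formula on $\rho\D$ to
\[
n\,u_t\circ\psi=\log|\det(\psi-A)|-\log|\det(\psi-A_{Q_t})|.
\]
The zeros of the second determinant give a non-negative contribution, which we drop. The Green function of $\rho\D$ is at most $\log(2/|\zeta-a|)$. So
\[
u_t(\psi(\zeta))\ge h_\rho(\zeta)-\frac1n\sum_a\log\frac2{|\zeta-a|},
\]
where $h_\rho$ is the Poisson integral of $u_t\circ\psi$ over $\rho\T$, and $a$ runs over the zeros of $\det(\psi-A)$ in $\rho\D$. There are at most $\cN_N(U)$ such zeros.

Average over the circle $|\zeta-\zeta_N|=y^3$. The mean of $h_\rho$ is $h_\rho(\zeta_N)$, and the mean of each logarithm is at most $\log(2/y^3)$. The Poisson kernel at $\zeta_N$ is at most $2$ for large $N$, uniformly in $\rho$. By \eqref{eq:tip},
\[
\log2-\beta\log L\ge-2\int_0^{2\pi}u_t^-(\psi(\rho e^{i\theta}))\,\frac{d\theta}{2\pi}-\frac{\cN_N(U)}n\,(3\beta\log L+\log2).
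\]
Averaging over $\rho$ and using \eqref{eq:loop}, we obtain
\[
\frac{\cN_N(U)}n\ge\frac{\beta-\epsilon}{3\beta}-o(1)=\frac16-o(1).
\]
Since $t<t_*$, this gives $\cN_N(U)\ge N^{1-t_*}$ for large $N$, and proves \eqref{eq:low}.

\step{6} Hausdorff convergence.
For the fixed outcome, Steps 1--5 hold for all $F$ and $U$. The spectra are uniformly bounded. By Step 1 with $t=1$, they eventually lie in any neighborhood of $K_1$. By Step 5 with $t_*=1$, they eventually meet each member of any finite cover of $\Gamma_1$ by disks centered on $\Gamma_1$. In the stated cases $K_1=\Gamma_1$, which finishes the proof.
\end{proof}

\begin{remark}
In case (G), the slit assumption was used for \eqref{eq:up} and \eqref{eq:low} only through Lemma \ref{lem:exposed}. These two statements therefore hold for every exposed curve with a H\"older continuous driving function.
\end{remark}

\section{Hermitian models}\label{sec:herm}
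This section explains what the model describes when $iX$ is replaced with $X$.

\subsection{Conformal welding}
Let $W$ be real and continuous, and consider the reverse flow
\[
\partial_th_t(z)=-\frac2{h_t(z)-W_t},\qquad h_0(z)=z.
\]
Non-real points never hit $W$, because $|\Im h_t|$ increases. The real points that hit $W$ by time $t$ form an interval $[x_-(t),x_+(t)]$, with $x_\pm(0)=W_0$. The distance between two real solutions on the same side of $W$ increases, so they cannot hit $W$ simultaneously. Hence the monotone functions $x_\pm$ are continuous.

If $s\mapsto W_{1-s}$ generates a slit, then $h_1$ maps $\C^+$ onto the complement of that slit and sends $x_-(t)$ and $x_+(t)$ to the same point. The pairing $x_-(t)\leftrightarrow x_+(t)$ is the \emph{conformal welding}. For $W=\sqrt\kappa B$ with $\kappa\le4$, it is the welding of $\mathrm{SLE}_\kappa$ studied in \cite{She16}.

\begin{theorem}\label{thm:weld}
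Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $H=[W]+X$. Then, in probability,
\[
\max_{1\le k\le N/2}\big(|\lambda_k-x_+(t_k)|+|\lambda_{N+1-k}-x_-(t_k)|\big)\to0.
\]
\end{theorem}

\begin{proof}
The matrix $iH$ is the matrix \eqref{eq:model} for the driving function $iW$. Its Loewner maps satisfy $g_t(iz)=ih_t(z)$, so its hulls are $i[x_-(t),x_+(t)]$. The singular values of $ix-iH$ are the numbers $|x-\lambda_j|$.

Fix $t\in(0,1]$ and $\epsilon>0$, and put $k=\lceil N^{1-t}\rceil$. Apply \ref{P2} to $i[x_+(t)+\epsilon,C]$ for a large $C$, at time $1$ if $t=1$ and at a slightly larger time than $t$ otherwise. Covering this interval by finitely many short ones shows that, with high probability, fewer than $k$ eigenvalues exceed $x_+(t)+\epsilon$. For $s<t$, statement \ref{P3} gives more than $k$ eigenvalues within $\epsilon$ of $x_+(s)$. Since $x_+$ is continuous, $\lambda_k\to x_+(t)$.

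By Lemma \ref{lem:HS}, we also have $\lambda_{\lfloor N/2\rfloor}\to W_0=x_+(0)$. Monotonicity in $k$ and the continuity of $x_+$ make the convergence uniform. The smallest eigenvalues are treated by applying this to $-H$.
\end{proof}

\begin{example}
For $W=0$, the $\lceil N^{1-t}\rceil$-th largest eigenvalue of $X$ tends to $2\sqrt t$ for each $t\in(0,1]$. Correspondingly, the spectrum of $A_N=iX$ fills the vertical slit $\gamma(t)=2i\sqrt t$ and its mirror image.
\end{example}

\subsection{Monotone convolution hemigroups}
Let $\Theta$ be a measure on $\R\times[0,1]$ with time marginal $2\,dt$. By \cite{HHM}, the Loewner integral equation
\begin{equation}\label{eq:LIE}
f_{s,t}(z)=z+\int_{\R\times[s,t]}\frac{\Theta(dx\,dr)}{x-f_{r,t}(z)},\qquad z\in\C^+,
\end{equation}
determines the reciprocal Cauchy transforms $f_{s,t}$ of a continuous monotone convolution hemigroup $(\mu_{s,t})$. Every such hemigroup for which $\mu_{0,t}$ has mean $0$ and variance $2t$ arises in this way.

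Put $r_j=1-t_j$, and let $v_j=v_j^{(N)}$ be real numbers with $v_1=0$ such that
\[
\Theta_N=\sum_{j=2}^N\frac2{jL}\,\delta_{(v_j,r_j)}\to\Theta\quad\text{weakly}.
\]
Such numbers exist for every $\Theta$. Indeed, if they are sampled independently from the normalized measures $\Theta(\cdot\times(r_{j-1},r_j])$, then Chebyshev's inequality gives this convergence in probability.

\begin{theorem}\label{thm:CH}
For $t\in[0,1]$, let $H^{(t)}$ be the upper left corner of size $\lfloor N^t\rfloor$ of $\diag(v_j)+X$. The spectral measure of $H^{(t)}$ at $e_1$ converges weakly to $\mu_{0,t}$, in probability.
\end{theorem}

\begin{proof}
Fix $z\in\C^+$. Put $\Phi_j=1/(f_{r_j,t}(z)-v_j)$ for $j\le N^t$, and $\Phi_j=0$ otherwise. Then $\|\Phi\|\le1/\Im z$. The integrand in \eqref{eq:LIE} is bounded and continuous, and the time marginal of $\Theta$ has no atoms. So the $k$-th entry of $\cI_N(\Phi)$ is $z-f_{r_k,t}(z)+o(1)$, uniformly in $k\le N^t$. Restricting all matrices to the corner and using Proposition \ref{prop:quad}, we obtain
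\[
(I-T^*\Phi)\Phi^{-1}(I-\Phi T)=\Phi^{-1}-T-T^*+T^*\Phi T=z-H^{(t)}+o(1)
\]
in operator norm, with high probability. The $(1,1)$ entry of the inverse of the left side is $\Phi_1=1/f_{0,t}(z)$. Since $\|(z-H^{(t)})^{-1}\|\le1/\Im z$, the Cauchy transform of the spectral measure converges in probability to $1/f_{0,t}(z)$. This implies the claim.
\end{proof}

\begin{remark}
Theorem \ref{thm:CH} realizes the Loewner chains of \cite{HHM} with finite variance as limits of classical matrix processes with independent increments. It is a continuous-time form of the asymptotic monotone independence in \cite{Len14}. Equation \eqref{eq:LIE} plays the role of the quadratic vector equation \cite{AEK19} for our variance profile.
\end{remark}

\appendix
\section{Concentration inequalities}\label{app}

\begin{lemma}\label{lem:conc}
Let $Y$ be a matrix with at most $a$ rows and with $b$ columns, whose entries are independent, centered and satisfy \ref{X2}. There are $C,c>0$, depending only on $b_0$, with the following properties.
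\begin{enumerate}[label=\rm(\arabic*)]
\item\label{c1} For $s>0$, we have $\PP\big(\|Y\|>C(\sqrt a+\sqrt b+s)\big)\le4e^{-s^2}$.
\item\label{c2} Suppose that the entries have variance $1$. Let $y_j$ be the rows of $Y$, and let $c_j\in\C$ satisfy $|c_j|\le1$. For $\epsilon\in(0,1]$,
\[
\PP\Big(\Big\|\sum_jc_j(y_j^*y_j-I)\Big\|>a\epsilon\Big)\le C\,81^be^{-ca\epsilon^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Statement \ref{c1} is \cite[Theorem 4.4.5]{Ver18}, applied to the real and imaginary parts. For \ref{c2} we may assume that the $c_j$ are real, so that the sum is Hermitian. For a unit vector $v$, the variables $|y_jv|^2-1$ are independent, centered and uniformly sub-exponential. Bernstein's inequality \cite[Theorem 2.8.1]{Ver18} gives
\[
\PP\Big(\Big|\sum_jc_j(|y_jv|^2-1)\Big|>\frac{a\epsilon}2\Big)\le2e^{-ca\epsilon^2}.
\]
The unit sphere of $\C^b$ has a $1/4$-net with at most $81^b$ points, and the norm of a Hermitian matrix is at most twice the largest modulus of its quadratic form on this net. A union bound completes the proof.
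\end{proof}

\end{document}
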